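\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=blue, citecolor=blue}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notations}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\rk}{\operatorname{\mathbf{R}}}
\newcommand{\cha}{\operatorname{char}}
\newcommand{\per}{\operatorname{perm}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Han}{\operatorname{Han}}
\newcommand{\ev}{\operatorname{ev}}
\renewcommand{\det}{\operatorname{det}}

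\begin{document}

\title[The Rank of Determinant Tensors]{An Almost Single Exponential Upper Bound for the Rank of Determinant Tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $n\times n$ determinant has tensor rank at most $2^{n(\log n)^{o(1)}}$ over every field. In characteristic zero, the published upper bounds are of the form $2^{(1-o(1))n\log n}$, while the lower bounds are single exponential, and our bound also holds for the Waring rank. In characteristic $p$, we lower the base of the known exponential upper bound from $p$ to $2^{(\log p)^{o(1)}}$ as $p\to\infty$. The proof is a recursion which combines a residue formula for the determinant with the non-rigidity of Walsh--Hadamard matrices.
\end{abstract}

\keywords{tensor rank, Waring rank, determinant, permanent, Hankel form, matrix rigidity}

\subjclass[2020]{Primary 14N07, Secondary 15A15, 15A69, 68Q17}

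\maketitle

\section{Introduction}

Regard the determinant $\det_n$ and the permanent $\per_n$ as multilinear forms in the rows of an $n\times n$ matrix over a field $\K$. The tensor rank $\rk(\det_n)$ is then the least number of terms in a formula
\[
\det_n(u_1,\ldots,u_n)=\sum_{j=1}^{r}\ell_{j,1}(u_1)\,\ell_{j,2}(u_2)\cdots\ell_{j,n}(u_n)
\]
with linear forms $\ell_{j,i}$, and similarly for $\rk(\per_n)$. In complexity theory, such a formula is called a set-multilinear circuit of depth three \cite{NW}.

The order of growth of $\rk(\per_n)$ is classical. The formulas of Ryser \cite{Ryser} and Glynn \cite{GlynnPerm} have fewer than $2^n$ terms, and a flattening gives the lower bound $\binom{n}{\lfloor n/2\rfloor}$. For the determinant, the gap is much wider. In characteristic zero, Han, Ju and Kim \cite{HJK} used recursive Koszul flattenings to prove $\rk(\det_n)\ge n^{n-1}/(n-1)!$, which is roughly $e^n$. In the other direction, Derksen \cite{Derksen} improved the trivial bound $n!$ to $(5/6)^{\lfloor n/3\rfloor}n!$. Houston, Goucher and Johnston \cite{HGJ} found a formula whose length is the Bell number $B_n$, and Ju, Choi and Kim \cite{JCK} shortened it to $B_n-2^{n-1}+n+1$. All these upper bounds are of size $n^{n-o(n)}$, as are the bounds for the Waring rank in \cite{JT,HGJ,JCK}. This gap led Han, Ju and Kim to ask whether $\rk(\det_n)$ is superpolynomial in $\rk(\per_n)$ \cite[Section 4]{HJK}.

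We show that the truth lies near the lower end of this range. There is an absolute constant $C$ such that, over every field and for every $n\ge2$,
\begin{equation}\label{eq:main}
\rk(\det_n)\le 2^{Cn\psi(n)},\qquad\text{where}\quad \psi(n)=2^{8\sqrt{\log\log n}}=(\log n)^{o(1)}
\end{equation}
(Theorems \ref{thm:main} and \ref{thm:charp}). In particular,
\[
\rk(\det_n)\le \rk(\per_n)^{(\log n)^{o(1)}}.
\]
In characteristic zero, a bound of the same form holds for the Waring ranks of the determinant and the Pfaffian (Corollary \ref{cor:Waring}). In characteristic $p>0$, one may replace $\psi(n)$ by $\psi(p)$ in \eqref{eq:main}, whereas the bounds of \cite{HGJ,JCK} are $p^{n-o(n)}$ for fixed $p$. Table \ref{table} summarizes the comparison.

\begin{table}[h!]
\centering
\begin{tabular}{|c|c|c|}
\hline
 & $\cha(\K)=0$ & $\cha(\K)=p$, $n\to\infty$\\
\hline
Derksen \cite{Derksen} & $\log n-O(1)$ & -\\
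Houston et al. \cite{HGJ} & $\log n-\log\log n+O(1)$ & $\log p$\\
Ju-Choi-Kim \cite{JCK} & $\log n-\log\log n+O(1)$ & $\log p$\\
Theorems \ref{thm:main} and \ref{thm:charp} & $(\log n)^{o(1)}$ & $(\log p)^{o(1)}$\\
\hline
\end{tabular}
\vspace{5pt}
\caption{Upper bounds for $\frac1n\log\rk(\det_n)$}
\label{table}
\end{table}

We do not prove that $\rk(\det_n)=2^{O(n)}$ in characteristic zero. Thus the question of Han, Ju and Kim remains open, but only up to a factor $(\log n)^{o(1)}$ in the exponent. Our bounds are asymptotic, and they give nothing new for small $n$.

The proof reduces $\det_n$ to much smaller determinants in three steps. First, a residue formula expresses the determinant through few mixed discriminants of block Hankel matrices. Here a Hankel matrix is a bilinear form $(f,v)\mapsto\lambda(fv)$ on a space of functions on a variety. Second, we choose the variety to be a power of a multiquadratic curve. Evaluation along a fiber of this curve is a Walsh--Hadamard transform, and the non-rigidity of this transform makes all the Hankel matrices simultaneously sparse. Third, the mixed discriminant of sparse block matrices is computed by two layers of small determinants, to which the same reduction is applied again.

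Several ingredients come from earlier work. Pratt \cite{Pratt} observed that the ordinary Hankel determinant has single exponential Waring rank, since it has few variables. The residue formula is in the spirit of the constant term proofs of MacMahon's master theorem \cite{Good}, and multiplication by evaluation on curves goes back to Chudnovsky and Chudnovsky \cite{CC}. The non-rigidity of Walsh--Hadamard matrices is a theorem of Alman and Williams \cite{AW}. The second step was suggested by the non-rigidity of Fourier and Toeplitz matrices, due to Dvir and Liu \cite{DL}. In characteristic $p$ we also use a congruence of Glynn \cite{GlynnMod}. We include proofs of the last congruence and of the Alman--Williams bound in the forms we need.

The paper is organized as follows. Section \ref{sec:prelim} collects the tools on tensor rank, mixed discriminants and rigidity. Section \ref{sec:Hankel} proves the residue formula and the reduction to Hankel forms. Section \ref{sec:sparse} constructs sparse spaces of Hankel forms and bounds the rank of sparse mixed discriminants. Section \ref{sec:det} solves the resulting recursion, and Section \ref{sec:charp} treats small characteristic.

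%--------------------------------------------------------------

\section{Preliminaries}\label{sec:prelim}

\begin{ntn}
We fix the following conventions.
\begin{itemize}
\item $\log$ : the logarithm to base $2$;
\item $[n]$ : the set $\{1,\ldots,n\}$;
\item $\psi(n)=2^{8\sqrt{\log\log n}}$ for $n\ge2$, and $\psi(1)=1$;
\item $c(k)=\max_{1\le j\le k}\frac1j\log\rk(\det_j)$ for a real number $k\ge1$;
\item $\sgn(s)$ : for a map $s$ between linearly ordered sets of the same finite size, its sign if $s$ is bijective, and $0$ otherwise.
\end{itemize}
Ranks are taken over $\K$ unless a subscript indicates another field. Algebras are commutative and unital. Finite sets are given an arbitrary linear order when one is needed.
\end{ntn}

\subsection{Tensor Rank}

We refer to \cite{Landsberg} for general background.

\begin{dfn}[Tensor rank]
A \emph{tensor of order $N$} is a multilinear form $T$ on a product $V_1\times\cdots\times V_N$ of finite dimensional vector spaces. Its \emph{rank} $\rk(T)$ is the least $r$ such that $T$ is a sum of $r$ products $\ell_1(u_1)\cdots\ell_N(u_N)$ of linear forms.
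\end{dfn}

After choosing bases, a tensor is the same as a function on a product $\Omega_1\times\cdots\times\Omega_N$ of finite sets. It has rank at most one if it is a product of functions of the individual arguments. For example, $\det_n$ is the function $\sgn$ on $[n]^n$. We use both points of view.

\begin{lem}\label{lem:basic}
The following hold for tensors of order $N$.
\begin{itemize}
\item[(i)] Rank is subadditive, and does not increase when each argument is composed with a linear map. In particular, it does not increase under restriction to subsets of the $\Omega_i$, extension by zero, pullback along maps $\Omega_i'\to\Omega_i$, or summation over the fibers of maps $\Omega_i\to\Omega_i'$.
\item[(ii)] The pointwise product of two functions satisfies $\rk(FF')\le\rk(F)\rk(F')$.
\item[(iii)] If $\K'/\K$ has degree $\delta$ and $T$ is defined over $\K$, then
\[
\rk_{\K'}(T)\le\rk_{\K}(T)\le\delta^N\rk_{\K'}(T).
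\]
\item[(iv)] If $|\Sigma|=N$, then the function on $\Sigma^N$ which indicates that the arguments are distinct has rank at most $2^N$.
\end{itemize}
\end{lem}

\begin{proof}
Parts (i) and (ii), and the first inequality of (iii), are immediate. For the second inequality, expand each linear form of a decomposition in a basis of $\K'$ over $\K$, and apply a $\K$-linear retraction $\K'\to\K$. Part (iv) is Ryser's formula: the function equals $\sum_{J\subseteq\Sigma}(-1)^{N-|J|}\prod_i\mathbf 1_J(s_i)$.
\end{proof}

Fixing one argument of $\det_{n+1}$ shows that $\rk(\det_n)\le\rk(\det_{n+1})$. The next lemma bounds the rank of a product of small determinants in which each argument chooses the place it occupies.

\begin{lem}\label{lem:block}
Let $\Sigma=\bigsqcup_a\Sigma_a$ and $\Gamma=\bigsqcup_a\Gamma_a$ be sets of size $N$ with $|\Gamma_a|\le k$ for all $a$, and let $\Omega=\bigsqcup_a\Sigma_a\times\Gamma_a$. Then the function
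\[
F\big((s_1,\gamma_1),\ldots,(s_N,\gamma_N)\big)=\sgn(s)\sgn(\gamma)
\]
on $\Omega^N$ has rank at most $2^{N(c(k)+1)}$. Here $s$ and $\gamma$ are regarded as maps $[N]\to\Sigma$ and $[N]\to\Gamma$.
\end{lem}

\begin{proof}
We may assume $|\Sigma_a|=|\Gamma_a|$ for all $a$, since otherwise $F=0$. Changing the orders only affects the overall sign, so we may also assume that the blocks are intervals, arranged in the same order in $\Sigma$ and in $\Gamma$.

Consider the maps $\theta:\Sigma\to\Gamma$ with $\theta(\Sigma_a)\subseteq\Gamma_a$ for all $a$. The sign of such a map is the product of the signs of its restrictions to the blocks. Multiplying decompositions of these determinants, we find functions $f_j$ on $\Omega$ such that
\[
\sgn(\theta)=\sum_{j=1}^r\prod_{\sigma\in\Sigma}f_j(\sigma,\theta(\sigma)),\qquad r\le\prod_a2^{|\Gamma_a|c(k)}=2^{Nc(k)}.
\]
If $s$ is bijective, we take $\theta=\gamma\circ s^{-1}$ and get $F=\sum_j\prod_if_j(s_i,\gamma_i)$. If $s$ is not bijective, then $F=0$. Hence $F$ is the product of $\sum_j\prod_if_j(s_i,\gamma_i)$ with the function of Lemma \ref{lem:basic}(iv).
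\end{proof}

\subsection{Mixed Discriminants}

For vector spaces $E$ and $U$, we equip $\bigoplus_j\Lambda^jE\otimes\Lambda^jU$ with the product
\[
(\alpha\otimes\beta)(\alpha'\otimes\beta')=(\alpha\wedge\alpha')\otimes(\beta\wedge\beta').
\]
This algebra is commutative, because the two signs produced by an exchange cancel. Products of elements of $E\otimes U$ are always taken in it.

\begin{dfn}[Mixed discriminant]
Suppose $\dim E=\dim U=N$, and identify $\Lambda^NE$ and $\Lambda^NU$ with $\K$. The \emph{mixed discriminant} is the tensor $D(Y_1,\ldots,Y_N)=Y_1\cdots Y_N$ on $(E\otimes U)^N$. For a subspace $\mathcal S\subseteq E\otimes U$, we write $D|_{\mathcal S}$ for its restriction to $\mathcal S^N$.
\end{dfn}

On matrices of rank one, we have
\begin{equation}\label{eq:rankone}
D(e_1\otimes u_1,\ldots,e_N\otimes u_N)=\det(e_1,\ldots,e_N)\det(u_1,\ldots,u_N).
\end{equation}

\subsection{Walsh--Hadamard Matrices}

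Let $H$ be the matrix with entries $H(T,S)=(-1)^{|S\cap T|}$, where $S,T\subseteq[m]$. It is invertible if $\cha(\K)\ne2$. The following lemma and its proof are due to Alman and Williams.

\begin{lem}[\cite{AW}]\label{lem:AW}
Let $m$ be even, let $h$ be an integer with $1\le h\le m/2$, and suppose $\cha(\K)=0$ or $\cha(\K)>m$. Then $H=H'+H''$, where $\rank H'\le5\exp(-2h^2/m)\,2^m$ and each row of $H''$ has at most $(m+1)^{6h}$ nonzero entries.
\end{lem}

\begin{proof}
Put $\rho=\exp(-2h^2/m)$. By Hoeffding's inequality, at most $\rho2^m$ subsets of $[m]$ have size at most $m/2-h$. Call $S$ \emph{balanced} if $\big||S|-m/2\big|\le h$. By symmetry, at most $2\rho2^m$ sets are unbalanced.

Choose a polynomial $q$ of degree at most $m/2-h$ with $q(j)=(-1)^j$ for the $m/2-h+1$ integers $2h\le j\le m/2+h$. The function $q(|S\cap T|)$ is a linear combination of the products $\mathbf 1_{I\subseteq S}\mathbf 1_{I\subseteq T}$ with $|I|\le m/2-h$, so its matrix has rank at most $\rho2^m$. Set $H'(T,S)=q(|S\cap T|)$ if both sets are balanced, and $H'(T,S)=H(T,S)$ otherwise. We have modified at most $2\rho2^m$ rows and $2\rho2^m$ columns, so $\rank H'\le5\rho2^m$.

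If $H''=H-H'$ is nonzero at $(T,S)$, then both sets are balanced and $|S\cap T|<2h$. The symmetric difference of $S$ and $[m]\setminus T$ then has size
\[
2|S\cap T|+m-|S|-|T|<6h.
\]
For a given $T$, this leaves at most $(m+1)^{6h}$ sets $S$.
\end{proof}

%--------------------------------------------------------------

\section{Reduction to Hankel Forms}\label{sec:Hankel}

In this section, we replace the rows of a determinant by structured matrices which depend on parameters. The basic identity says that a large class of such replacements leaves one coefficient unchanged.

Let $P$ be a vector space with basis $f_1,\ldots,f_d$ and dual basis $\xi_1,\ldots,\xi_d$. Let $t_1,\ldots,t_d$ be indeterminates, and put $f_t=\sum_it_if_i$. We view elements of $P^*\otimes U$ as linear maps $P\to U$, and extend scalars without comment.

\begin{lem}[Residue formula]\label{lem:residue}
Let $u_1,\ldots,u_d\in U$. For each $i$, let
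\[
\omega_i\in P^*\otimes U\otimes\K[t_1,\ldots,t_d][t_i^{-1}]
\]
satisfy $\omega_i(f_t)=u_i$. Then the coefficient of $(t_1\cdots t_d)^{-1}$ in $\omega_1\cdots\omega_d$ is
\[
(\xi_1\wedge\cdots\wedge\xi_d)\otimes(u_1\wedge\cdots\wedge u_d).
\]
\end{lem}

\begin{proof}
Put $\eta_i=\omega_i-t_i^{-1}\xi_i\otimes u_i$, so that $\eta_i(f_t)=0$. We expand
\[
\omega_1\cdots\omega_d=\sum_{I\subseteq[d]}\ \prod_{i\in I}\eta_i\ \prod_{j\notin I}t_j^{-1}\xi_j\otimes u_j.
\]
The term $I=\emptyset$ gives the claimed value. We show that a term with $I\ne\emptyset$ contributes nothing.

For $i\in I$ and $j\notin I$, the element $\eta_i$ is polynomial in $t_j$. Hence we obtain the coefficient of $\prod_{j\notin I}t_j^{-1}$ by setting $t_j=0$ in each $\eta_i$, for all $j\notin I$. We may also delete the components of $\eta_i$ along these $\xi_j$, since each $\xi_j$ already occurs in the second product. Let $\bar\eta_i$ be the result of both operations. It involves only the $\xi_{i'}$ with $i'\in I$, and it annihilates the nonzero vector $\sum_{i'\in I}t_{i'}f_{i'}$.

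Thus, over the field $\K(t_i:i\in I)$, all the $\bar\eta_i$ lie in $E_I\otimes U$ for a single space $E_I$ of dimension $|I|-1$. Their product lies in $\Lambda^{|I|}E_I\otimes\Lambda^{|I|}U=0$.
\end{proof}

When $P$ is a space of functions, the equation $\omega_i(f_t)=u_i$ can be solved by dividing by $f_t$ near a point.

\begin{dfn}[Hankel form, depth]
Let $A$ be a $\K$-algebra, and let $P\subseteq A$ be a subspace of finite dimension $d$.
\begin{itemize}
\item[(i)] A \emph{Hankel form} on $P$ is a bilinear form $(f,v)\mapsto\lambda(fv)$ with $\lambda\in A^*$. The Hankel forms constitute a subspace $\Han(P)\subseteq P^*\otimes P^*$.
\item[(ii)] We say that $P$ has \emph{depth at most $B$} if there are $\K$-algebra homomorphisms $\xi_1,\ldots,\xi_d:A\to\K$ which restrict to a basis of $P^*$, and whose kernels $\mm_i$ satisfy $P\cap\mm_i^B=0$.
\end{itemize}
\end{dfn}

\begin{ex}
Let $P\subseteq\K[x]$ consist of the polynomials of degree less than $d$, where $|\K|\ge d$. In the monomial basis, $\Han(P)$ is the space of ordinary Hankel matrices. Evaluation at $d$ distinct points shows that $P$ has depth at most $d$. On varieties of higher dimension, the depth can be far smaller than $\dim P$.
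\end{ex}

\begin{pro}\label{prop:Hankel}
Let $P\subseteq A$ have dimension $d$ and depth at most $B$. Let $k\ge1$ and $N=dk$, and suppose $|\K|>BN$. Put $E=U=P^*\otimes\K^k$ and
\[
\mathcal H=\Han(P)\otimes\K^k\otimes\K^k\subseteq E\otimes U.
\]
Then $\rk(\det_N)\le(3B)^N\rk(D|_{\mathcal H})$.
\end{pro}

\begin{proof}
Take $\xi_i$ and $\mm_i$ as in the definition, and let $f_1,\ldots,f_d$ be the dual basis of $P$. Since $\xi_i(f_t)=t_i$, the polynomial $t_i-f_t$ has coefficients in $\mm_i$. Set
\[
q_i=\sum_{j=0}^{B-1}t_i^{-j-1}(t_i-f_t)^j.
\]
Then $q_if_t=1-t_i^{-B}(t_i-f_t)^B\equiv1$ modulo $\mm_i^B$.

As $P\cap\mm_i^B=0$, there is a linear projection $\pi_i:A\to P$ which vanishes on $\mm_i^B$. For $u\in P^*$, define a bilinear form on $P$ by
\[
\kappa_i(u)(f,v)=u\big(\pi_i(q_ifv)\big).
\]
This is an element of $\Han(P)\otimes\K[t_1,\ldots,t_d][t_i^{-1}]$. It depends linearly on $u$, and $\kappa_i(u)(f_t,v)=u(v)$. Tensoring $\kappa_i$ with the identity of $\K^k$ gives a linear map
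\[
\omega_i:U\longrightarrow P^*\otimes U\otimes\K[t_1,\ldots,t_d][t_i^{-1}],\qquad\omega_i(u)(f_t)=u,
\]
whose values have coefficients in $\Han(P)\otimes\K^k$.

Now regard $E$ as a direct sum of $k$ copies of $P^*$. For $g\in[k]$, let $\omega_{g,i}$ be the map $\omega_i$, written in new variables $t_{g,1},\ldots,t_{g,d}$ and placed in the $g$-th copy. Its values have coefficients in $\mathcal H$. Given $N$ vectors $u_{g,i}\in U$, we apply Lemma \ref{lem:residue} for each $g$ and multiply the results. Up to a fixed nonzero scalar, we find that $\det\big((u_{g,i})_{g,i}\big)$ is the coefficient of $\prod_{g,i}t_{g,i}^{-1}$ in
\begin{equation}\label{eq:Laurent}
D\big((\omega_{g,i}(u_{g,i}))_{g,i}\big).
\end{equation}

Each $q_i$ is homogeneous of degree $-1$, and negative powers of $t_{g,i}$ come only from $\omega_{g,i}$. Hence \eqref{eq:Laurent} belongs to the space $\mathcal L$ of Laurent polynomials in $N$ variables which are homogeneous of degree $-N$ and have all exponents at least $-B$. Multiplication by $\prod t_{g,i}^B$ identifies $\mathcal L$ with the space of forms of degree $(B-1)N$. Therefore
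\[
\dim\mathcal L=\binom{BN-1}{N-1}\le(3B)^N.
\]
Since $|\K^\times|>(B-1)N$, evaluations at points of $(\K^\times)^N$ span $\mathcal L^*$. The required coefficient is thus a fixed linear combination of at most $(3B)^N$ evaluations. Each evaluation of \eqref{eq:Laurent} is obtained from $D|_{\mathcal H}$ by composing its arguments with linear maps $U\to\mathcal H$, and Lemma \ref{lem:basic}(i) completes the proof.
\end{proof}

%--------------------------------------------------------------

\section{Sparse Hankel Forms}\label{sec:sparse}

To use Proposition \ref{prop:Hankel}, we need a space $P$ of small depth for which $D|_{\mathcal H}$ has small rank. We first construct a space whose Hankel forms are all supported on one sparse graph, with respect to a slightly redundant system of coordinates.

\begin{pro}\label{prop:curve}
Let $m,h,L$ be positive integers such that
\begin{equation}\label{eq:parameters}
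m\text{ is even},\qquad h\le m/2,\qquad 10L(m+1)\le\exp(2h^2/m),
\end{equation}
and put $M=2^{mL}$. Suppose that $\cha(\K)=0$ or $\cha(\K)>2m$, and that $1,\ldots,2m$ are squares in $\K$. Then there are a $\K$-algebra $A$, a subspace $P\subseteq A$, linear forms $\varphi_1,\ldots,\varphi_M\in P^*$, and a set $G\subseteq[M]\times[M]$ such that:
\begin{itemize}
\item[(i)] $M/2\le\dim P\le M$;
\item[(ii)] $P$ has depth at most $Lm2^m$;
\item[(iii)] $|G|\le M(m+1)^{13hL}$, and $\Han(P)$ is contained in the span of the $\varphi_a\otimes\varphi_b$ with $(a,b)\in G$.
\end{itemize}
\end{pro}

The construction uses the curve with coordinate ring
\[
A_1=\K[x,y_1,\ldots,y_m]\big/\big(y_i^2-x-i:\ i\in[m]\big).
\]
This ring is free over $\K[x]$, with basis $y^S=\prod_{i\in S}y_i$ for $S\subseteq[m]$. No nonempty product of distinct polynomials $x+i$ is a square in $\K(x)$. Hence their square roots generate a field extension of degree $2^m$, and $A_1$ is a domain.

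Let $W$ be the $\K$-span of the $y^S$, and let $W^2$ be the span of the products of two elements of $W$. Fix square roots of $1,\ldots,2m$. For $0\le j\le m$ and $T\subseteq[m]$, let $(j,T)$ denote the point of the curve with
\[
x=j,\qquad y_i=-\sqrt{i+j}\ \ (i\in T),\qquad y_i=\sqrt{i+j}\ \ (i\notin T).
\]
Let $Z$ be the set of these $(m+1)2^m$ points. We have
\begin{equation}\label{eq:fiber}
y^S(j,T)=H(T,S)\,\beta_{j,S},\qquad\text{where}\quad\beta_{j,S}=\prod_{i\in S}\sqrt{i+j}\ne0.
\end{equation}

\begin{lem}\label{lem:curve}
Under the assumptions of Proposition \ref{prop:curve}, the following hold.
\begin{itemize}
\item[(i)] The evaluation map $W^2\to\K^Z$ is injective.
\item[(ii)] For each $z\in Z$, there is an algebra homomorphism $A_1\to\K[s]/(s^{m2^m})$ which is injective on $W$ and sends the maximal ideal of $z$ into $(s)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) We have $y^Sy^{S'}=y^{S\triangle S'}\prod_{i\in S\cap S'}(x+i)$. So every element of $W^2$ has the form $\sum_Sg_S(x)y^S$ with $\deg g_S\le m$. Suppose that it vanishes on $Z$. By \eqref{eq:fiber} and the invertibility of $H$, we get $g_S(j)=0$ for all $S$ and all $0\le j\le m$. Hence every $g_S$ is zero.

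(ii) Let $z=(j,T)$. Define $A_1\to\K[[s]]$ by sending $x$ to $j+s$, and $y_i$ to the square root of $i+j+s$ with constant term $y_i(z)$. This map sends the maximal ideal of $z$ into $(s)$.

For $0\ne w\in W$, let $\operatorname{Nm}(w)$ be the product of the $2^m$ conjugates $w(\pm y_1,\ldots,\pm y_m)$. It is nonzero because $A_1$ is a domain. As a formal polynomial in the $y_i$, it is even in each variable and has total degree at most $m2^m$. Thus in $A_1$ it is a nonzero polynomial in $x$ of degree at most $m2^{m-1}$, and its image in $\K[[s]]$ has order at most $m2^{m-1}$. Since $w$ divides $\operatorname{Nm}(w)$, the image of $w$ is nonzero modulo $s^{m2^m}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
Write $H=H'+H''$ as in Lemma \ref{lem:AW}. Let $W_0\subseteq W$ consist of the elements $w=\sum_Sw_Sy^S$ such that $H'$ annihilates the vector $(\beta_{j,S}w_S)_S$ for every $0\le j\le m$. By \eqref{eq:parameters}, its codimension is at most
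\[
5(m+1)\exp(-2h^2/m)\,2^m\le\frac{2^m}{2L}.
\]
For $w\in W_0$, equation \eqref{eq:fiber} gives
\begin{equation}\label{eq:sparseev}
w(j,T)=\sum_SH''(T,S)\,\beta_{j,S}\,w_S,
\end{equation}
and this sum has at most $(m+1)^{6h}$ nonzero coefficients.

Put $A=A_1^{\otimes L}$ and $P=W_0^{\otimes L}$. Then $M\ge\dim P\ge M(1-\frac1{2L})^L\ge M/2$, which is (i).

A tensor product of injective linear maps is injective. By Lemma \ref{lem:curve}(i), the space $(W^2)^{\otimes L}$ therefore embeds into the space of functions on $Z^L$. It contains all products of two elements of $P$, and it contains $P$ itself since $1\in W$. Writing $\ev_z\in P^*$ for evaluation at $z\in Z^L$, we conclude that the $\ev_z$ span $P^*$, and that the $\ev_z\otimes\ev_z$ span $\Han(P)$.

Choose points of $Z^L$ whose evaluations form a basis of $P^*$. For each of them, Lemma \ref{lem:curve}(ii) provides a homomorphism
\[
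A\longrightarrow\K[s_1,\ldots,s_L]\big/\big(s_1^{m2^m},\ldots,s_L^{m2^m}\big)
\]
which is injective on $P$ and sends the maximal ideal $\mm$ of the point into $(s_1,\ldots,s_L)$. This homomorphism kills $\mm^{Lm2^m}$, which proves (ii).

Finally, let $\varphi_1,\ldots,\varphi_M$ be the restrictions to $P$ of the coordinate functions of $W^{\otimes L}$ in its monomial basis. By \eqref{eq:sparseev}, each $\ev_z$ is a linear combination of the $\varphi_a$ with $a$ in a set $I_z$ of size at most $(m+1)^{6hL}$. Put $G=\bigcup_{z\in Z^L}I_z\times I_z$. Then $\Han(P)$ lies in the required span, and
\[
|G|\le(m+1)^LM\cdot(m+1)^{12hL}\le M(m+1)^{13hL}.\qedhere
\]
\end{proof}

Next we bound the mixed discriminant on a space of sparse block matrices. No assumption on the graph is needed apart from its number of edges.

\begin{pro}\label{prop:sparse}
Let $E$ and $U$ have dimension $N$, and let $e_{a,g}\in E$ and $u_{a,g}\in U$ be vectors indexed by $(a,g)\in[M]\times[k]$. For $G\subseteq[M]\times[M]$, let
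\[
\mathcal S=\operatorname{span}\{e_{a,g}\otimes u_{b,g'}:\ (a,b)\in G,\ g,g'\in[k]\}.
\]
If $Mk\le2N$, $|G|\le N$, and $k!\ne0$ in $\K$, then $\rk(D|_{\mathcal S})\le2^{N(2c(k)+8)}$.
\end{pro}

\begin{proof}
Let $\Omega$ be the set of pairs $(\rho,\gamma)=((a,g),(b,g'))$ with $(a,b)\in G$. We call $(a,b)$ the \emph{edge} of such a pair. The given spanning set of $\mathcal S$ contains a basis. By \eqref{eq:rankone}, it therefore suffices to bound the rank of the function
\[
\big((\rho_i,\gamma_i)\big)_{i\in[N]}\longmapsto\det(e_{\rho_1},\ldots,e_{\rho_N})\det(u_{\gamma_1},\ldots,u_{\gamma_N})
\]
on $\Omega^N$.

For a subset $I\subseteq[M]\times[k]$ of size $N$, let $\sgn_I(\rho)$ be the sign of $\rho$ as a map $[N]\to I$, and let it be $0$ if some $\rho_i\notin I$. The first determinant is a linear combination of the functions $\sgn_I(\rho)$, and likewise for the second. So our function is a linear combination of at most $(2^{Mk})^2\le2^{4N}$ functions
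\[
F=\sgn_I(\rho)\sgn_J(\gamma).
\]

Fix $I$ and $J$. Consider the maps $\nu:G\to\{0,\ldots,k\}$ whose values sum to $N$. There are at most $\binom{N+|G|}{N}\le2^{2N}$ of them. To each $\nu$ we attach the set of $N$ \emph{slots}
\[
\Sigma_\nu=\{(a,b,j):\ (a,b)\in G,\ 1\le j\le\nu(a,b)\}.
\]
Define a function on $\Omega^N$ by
\begin{equation}\label{eq:slots}
F_\nu=\sum_s\big(\sgn(s)\sgn_I(\rho)\big)\big(\sgn(s)\sgn_J(\gamma)\big),
\end{equation}
where each $s_i$ ranges independently over the slots $(a,b,j)$ such that $(a,b)$ is the edge of $(\rho_i,\gamma_i)$.

The summand equals $F$ if $s$ is a bijection onto $\Sigma_\nu$, and is zero otherwise. If each edge $(a,b)$ occurs exactly $\nu(a,b)$ times among the arguments, then the number of such bijections is $\nu!=\prod_{(a,b)}\nu(a,b)!$, which is nonzero in $\K$. Otherwise there are none. Moreover, $F$ vanishes whenever an edge occurs more than $k$ times, since two of the $\rho_i$ then coincide. Hence
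\[
F=\sum_\nu\frac{F_\nu}{\nu!}.
\]

It remains to bound $\rk(F_\nu)$. Regard the summand of \eqref{eq:slots} as a function of the $N$ triples $(\rho_i,\gamma_i,s_i)$. For its first factor, partition both $\Sigma_\nu$ and $I$ according to the index $a$. Then $s_i$ and $\rho_i$ lie in corresponding blocks, and the blocks of $I$ have size at most $k$. By Lemmas \ref{lem:block} and \ref{lem:basic}(i), this factor has rank at most $2^{N(c(k)+1)}$. The same holds for the second factor, with the partitions according to $b$. Summation over the $s_i$ does not increase the rank, so $\rk(F_\nu)\le2^{N(2c(k)+2)}$. Multiplying by $2^{2N}\cdot2^{4N}$ gives the result.
\end{proof}

%--------------------------------------------------------------

\section{Determinant Tensors}\label{sec:det}

The three propositions combine into the following recursive inequality.

\begin{lem}\label{lem:step}
Let $m,h,L$ satisfy \eqref{eq:parameters}, put $M=2^{mL}$, and let $n\ge2M(m+1)^{13hL}$. Suppose that $\cha(\K)=0$ or $\cha(\K)>n$, and that $|\K|>n^2$. Then
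\[
\frac1n\log\rk(\det_n)\le4\,c(4n/M)+8m+2\log L+20.
\]
\end{lem}

\begin{proof}
Let $\K'=\K(\sqrt1,\ldots,\sqrt{2m})$, an extension of degree at most $2^{2m}$. As $n\ge2m$, we may apply Proposition \ref{prop:curve} over $\K'$. Put
\[
d=\dim P,\qquad k=\lceil n/d\rceil,\qquad N=dk,\qquad B=Lm2^m.
\]
From $M/2\le d\le M\le n$, we obtain
\[
n\le N\le2n,\qquad Mk\le2N,\qquad k\le4n/M,\qquad k\le n.
\]
We also have $|G|\le n\le N$. Finally, $B\le(m+1)^LM\le n/2$, so $BN\le n^2<|\K'|$.

Thus Proposition \ref{prop:Hankel} applies over $\K'$. Let $\varepsilon_1,\ldots,\varepsilon_k$ be the standard basis of $(\K')^k$, and put $e_{a,g}=u_{a,g}=\varphi_a\otimes\varepsilon_g$. By Proposition \ref{prop:curve}(iii), the space $\mathcal H$ is contained in the space $\mathcal S$ of Proposition \ref{prop:sparse}, whose hypotheses we have just checked. Since extending the field does not increase $c(k)$, we get
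\[
\rk_{\K'}(\det_N)\le(3B)^N2^{N(2c(k)+8)}.
\]
Now use Lemma \ref{lem:basic}(iii) and the inequality $\log(3B)\le2+\log L+2m$. They give
\[
\log\rk(\det_n)\le\log\rk(\det_N)\le N\big(2c(k)+4m+\log L+10\big).
\]
The lemma follows from $N\le2n$ and $k\le4n/M$.
\end{proof}

\begin{thm}\label{thm:main}
There is an absolute constant $C_1$ such that
\[
\rk(\det_n)\le2^{C_1n\psi(n)}
\]
whenever $\cha(\K)=0$ or $\cha(\K)>n$.
\end{thm}

\begin{proof}
Assume first that $|\K|>n^2$. We prove $\log\rk(\det_n)\le C_0n\psi(n)$ by induction on $n$. Note that the assumptions on $\K$ remain valid for all smaller values of $n$. Let $n_0$ be a large absolute constant, and put $C_0=\max(21,\log n_0)$. For $n\le n_0$, the claim follows from $\rk(\det_n)\le n!$.

Let $n>n_0$. Write $\ell=\log n$ and $v=\log\ell$, so that $\psi(n)=2^{8\sqrt v}$. We choose
\[
m=2\lceil\psi(n)\rceil,\qquad h=\lceil m^{2/3}\rceil,\qquad\mu=13h\log(m+1),\qquad L=\left\lfloor\frac{\ell-1}{m+\mu}\right\rfloor.
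\]
As $n\to\infty$, we have
\begin{equation}\label{eq:asymptotics}
m=\ell^{o(1)},\qquad v=o(m^{1/3}),\qquad\mu/m=o(m^{-1/4}).
\end{equation}
The estimates below follow from \eqref{eq:asymptotics} once $n_0$ is large enough, independently of $C_0$ and $\K$.

We have $L\ge1$, $h\le m/2$, and
\[
10L(m+1)\le20\ell=20\cdot2^v\le\exp(2m^{1/3})\le\exp(2h^2/m).
\]
So \eqref{eq:parameters} holds. With $M=2^{mL}$, the choice of $L$ gives
\[
\log\big(2M(m+1)^{13hL}\big)=1+L(m+\mu)\le\ell,
\]
and hence Lemma \ref{lem:step} applies.

Next we estimate $4n/M$. From $\ell-1<(L+1)(m+\mu)$ and $L\le\ell/m$, we get
\[
\log(4n/M)=2+\ell-mL\le3+m+\mu+\frac{\mu}{m}\,\ell\le\ell\,m^{-1/4}\le2^{v-2\sqrt v}\le2^{(\sqrt v-1)^2}.
\]
Thus every positive integer $j\le4n/M$ satisfies $j<n$ and $\psi(j)\le2^{8(\sqrt v-1)}=2^{-8}\psi(n)$. By induction,
\[
c(4n/M)\le2^{-8}C_0\psi(n).
\]
We also have $8m+2\log L+20\le16\psi(n)+2v+36\le20\psi(n)$. Lemma \ref{lem:step} now yields
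\[
\frac1n\log\rk(\det_n)\le\Big(\frac{C_0}{64}+20\Big)\psi(n)\le C_0\psi(n),
\]
which completes the induction.

If $|\K|\le n^2$, then $\K$ is finite of characteristic greater than $n$, and its quadratic extension has more than $n^2$ elements. By Lemma \ref{lem:basic}(iii), the theorem holds with $C_1=C_0+1$.
\end{proof}

The \emph{Waring rank} of a form of degree $n$ is the least number of $n$-th powers of linear forms whose span contains it. We write $\circ$ for the entrywise product of matrices.

\begin{cor}\label{cor:Waring}
Let $\cha(\K)=0$. Each of the following is at most $2^{O(n\psi(n))}=2^{n(\log n)^{o(1)}}$:
\begin{itemize}
\item[(i)] the Waring rank of the $n\times n$ determinant;
\item[(ii)] the Waring rank of the $2n\times2n$ Pfaffian;
\item[(iii)] the least $r$ for which there are constant matrices $Q_1,\ldots,Q_r$ such that $\per(Y)=\sum_{j=1}^r\det(Q_j\circ Y)$ for all $n\times n$ matrices $Y$.
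\end{itemize}
\end{cor}

\begin{proof}
By polarization, a product of $n$ linear forms has Waring rank at most $2^{n-1}$. This gives (i).

Every perfect matching of $[2n]$ joins $S$ to its complement $S^c$ for exactly $2^n$ subsets $S$. Hence $2^n\operatorname{Pf}(Y)=\sum_{|S|=n}\pm\det(Y_{S,S^c})$, and (ii) follows from (i).

For (iii), a decomposition of $\det_n$ with $r$ terms gives matrices $Q_j$ with $\sgn(\sigma)=\sum_j\prod_i(Q_j)_{i,\sigma(i)}$ for every permutation $\sigma$. Multiply this equation by $\sgn(\sigma)\prod_iY_{i,\sigma(i)}$ and sum over $\sigma$.
\end{proof}

\begin{rem}
Over $\mathbb C$, decompositions as short as those of Theorem \ref{thm:main} must contain large coefficients. Indeed, taking $Y$ to be the all-ones matrix in the proof of (iii) gives $n!=\sum_j\det(Q_j)$. If all coefficients of the linear forms are at most $b$ in absolute value, then Hadamard's inequality gives $r\ge n!/(b\sqrt n)^n$. Thus $r=n^{o(n)}$ forces $b\ge n^{1/2-o(1)}$.
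\end{rem}

%--------------------------------------------------------------

\section{Positive Characteristic}\label{sec:charp}

Throughout this section, $\cha(\K)=p>0$. We show that determinants of every size reduce to determinants of size $p-1$, to which Theorem \ref{thm:main} applies. The reduction rests on the following congruence.

\begin{lem}[Glynn \cite{GlynnMod}]\label{lem:Glynn}
Let $Y=(Y_{ij})$ be a $b\times b$ matrix of indeterminates. Let $(\nu_{ij})$ be a matrix of nonnegative integers whose row and column sums all equal $p-1$. Then the coefficient of $\prod Y_{ij}^{\nu_{ij}}$ in $\det(Y)^{p-1}$ is $(-1)^b/\prod\nu_{ij}!$.
\end{lem}

\begin{proof}
We may assume that $\K$ is algebraically closed. The ideal $(x_1^p,\ldots,x_b^p)$ of $\K[x_1,\ldots,x_b]$ is stable under $\operatorname{GL}_b$. The top degree of the quotient ring is spanned by $(x_1\cdots x_b)^{p-1}$, so $\operatorname{GL}_b$ acts on it by a character. Diagonal matrices show that this character is $\det^{p-1}$. Hence $\det(Y)^{p-1}$ is the coefficient of $(x_1\cdots x_b)^{p-1}$ in $\prod_i(\sum_jY_{ij}x_j)^{p-1}$. The claim follows from the multinomial theorem and $(p-1)!=-1$.
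\end{proof}

The next proof uses the relation between the row, column and symbol signs of an edge coloring. Glynn \cite{GlynnAT} combined the same relation for Latin squares with Lemma \ref{lem:Glynn} in his work on the Alon--Tarsi conjecture.

\begin{lem}\label{lem:charp}
If $p-1$ divides $N$, then $\rk(\det_N)\le2^{N(2c(p-1)+1)}$.
\end{lem}

\begin{proof}
Put $k=p-1$, $N=bk$ and $X=[b]\times[k]$, with the lexicographic order. Write $a(x)$ for the first coordinate of $x\in X$. We regard $\det_N$ as the function $\sgn(\sigma)$ of the $N$ values of a map $\sigma:X\to X$. For a map $\chi:X\to[k]$, define $\alpha,\beta:X\to X$ by
\[
\alpha(x)=\big(a(x),\chi(x)\big),\qquad\beta(x)=\big(a(\sigma(x)),\chi(x)\big).
\]
We claim that
\begin{equation}\label{eq:coloring}
(-1)^b\sgn(\sigma)=\sum_\chi\sgn(\alpha)\cdot\big(\sgn(\beta)\sgn(\sigma)\big).
\end{equation}

Both sides vanish unless $\sigma$ is bijective, so assume that it is. Form the $k$-regular bipartite multigraph on two copies of $[b]$ which has an edge from $a(x)$ to $a(\sigma(x))$ for each $x\in X$. Let $(\nu_{ij})$ be its matrix of edge multiplicities.

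The maps $\alpha$ and $\beta$ are both bijective exactly when $\chi$ is a proper edge coloring of this multigraph. In that case the edges of color $g$ form the graph of a permutation $\pi_g$ of $[b]$, and $\beta\alpha^{-1}(i,g)=(\pi_g(i),g)$. Hence $\sgn(\alpha)\sgn(\beta)=\prod_g\sgn(\pi_g)$. Conversely, each tuple $(\pi_1,\ldots,\pi_k)$ whose permutation matrices sum to $(\nu_{ij})$ arises from exactly $\prod\nu_{ij}!$ colorings. Therefore $\sum_\chi\sgn(\alpha)\sgn(\beta)$ equals $\prod\nu_{ij}!$ times the coefficient in Lemma \ref{lem:Glynn}. This product is $(-1)^b$, which proves \eqref{eq:coloring}.

Now regard the summand of \eqref{eq:coloring} as a function of the $N$ pairs $(\sigma(x),\chi(x))$. The factor $\sgn(\alpha)$ is a product of $b$ determinants of size $k$, so it has rank at most $2^{Nc(k)}$. Since $\beta(x)$ and $\sigma(x)$ have the same first coordinate, Lemma \ref{lem:block} bounds the rank of $\sgn(\beta)\sgn(\sigma)$ by $2^{N(c(k)+1)}$. Summation over the values $\chi(x)$ does not increase the rank.
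\end{proof}

\begin{thm}\label{thm:charp}
There is an absolute constant $C$ such that, over every field of characteristic $p>0$ and for every $n\ge1$,
\[
\rk(\det_n)\le2^{Cn\psi(\min(n,p))}.
\]
\end{thm}

\begin{proof}
For $n<p$, this is Theorem \ref{thm:main}. The same theorem gives $c(p-1)\le C_1\psi(p)$. For $n\ge p$, choose a multiple $N$ of $p-1$ with $n\le N\le2n$. By Lemma \ref{lem:charp},
\[
\log\rk(\det_n)\le\log\rk(\det_N)\le2n\big(2C_1\psi(p)+1\big).
\]
So we may take $C=4C_1+2$.
\end{proof}

Theorems \ref{thm:main} and \ref{thm:charp} together prove \eqref{eq:main}. The factor $\psi(n)$ reflects the depth of the recursion: there are about $\sqrt{\log\log n}$ rounds, and each round replaces one layer of determinants by two, as in \eqref{eq:slots}. A different choice of parameters in Lemma \ref{lem:step} does not remove this loss. We are left with the following question, to which an affirmative answer would settle the question of Han, Ju and Kim in the negative.

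\begin{question}
Is there an absolute constant $C$ such that $\rk(\det_n)\le C^n$ for all $n$ and over every field?
\end{question}

\end{document}
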